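\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\dad}{\mathrm{dad}}
\newcommand{\Iso}{\mathrm{Iso}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\Aww}{A_{\omega\omega}}
\allowdisplaybreaks

\title[Nuclear dimension of twisted groupoid C*-algebras]{Nuclear dimension of twisted groupoid C*-algebras: a bound independent of the dynamic asymptotic dimension}
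\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the reduced $\Cs$-algebra of a twisted \'etale groupoid $G$ of finite dynamic asymptotic dimension has nuclear dimension at most $\dim(G^0)+1$. The value of the dynamic asymptotic dimension does not enter the bound, and nothing further is assumed about the isotropy or the ideal structure. The bound is optimal for ample groupoids, and within one of optimal in every other dimension. It passes to increasing unions, and so covers, for example, all free actions of countable abelian groups on compact metrisable spaces. We also give the optimal additive bound for subhomogeneous twisted groupoid $\Cs$-algebras.
\end{abstract}

\maketitle

\section{Introduction}
Nuclear dimension, defined by Winter and Zacharias \cite{WZ10}, extends covering dimension from spaces to nuclear $\Cs$-algebras, and its finiteness is the regularity hypothesis in the classification of the simple ones. For simple $\Cs$-algebras its only values are $0$, $1$ and $\infty$ \cite{CETWW21,CE20}. Without simplicity every value occurs, and the available upper bounds are typically products of several dimensions.

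Twisted \'etale groupoids are a case in point. Guentner, Willett and Yu defined the dynamic asymptotic dimension $\dad(G)$ of an \'etale groupoid $G$, and the estimate
\begin{equation}\label{eq:old}
\dn(C_r^*(G;\Sigma))\leq(\dad(G)+1)(\dim(G^0)+1)-1
\end{equation}
was proved in three stages: for principal groupoids in \cite{GWY17}, for twists over principal groupoids in \cite{CDGHV}, and in general by B\"onicke and Li \cite[Theorem~B]{BL}. In each case the algebra is cut into $\dad(G)+1$ subhomogeneous pieces, and every piece is given its own $\dim(G^0)+1$ colours.

Recent work shows that this can be wasteful. According to \cite{OAI}, a separable $\Cs$-algebra of finite nuclear dimension with no non-zero elementary subquotient is $\mathcal Z$-stable and has nuclear dimension at most one. That hypothesis fails as soon as $G$ has a single locally closed orbit with finite isotropy. Guo, Li, Zhang and Zhu \cite{GLZZ} obtained the bound one for uniform Roe algebras of spaces with property~A, which do have elementary subquotients. Evington, Faurot and Schafhauser \cite{EFS} obtained bounds within one of optimal for a class of full extensions with stable ideal. For general groupoids, we know of no improvement of \eqref{eq:old}.

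Our main result removes the dynamic asymptotic dimension from the estimate (see Theorem~\ref{thm:main}):

\begin{thmx}\label{Thm:A}
Let $\Sigma$ be a twist over a second-countable, locally compact, Hausdorff \'etale groupoid $G$. Suppose that $\dad(G)<\infty$ or, more generally, that every compact subset of $G$ lies in an open subgroupoid of finite dynamic asymptotic dimension. Then
$$\dn(C_r^*(G;\Sigma))\leq\dim(G^0)+1.$$
\end{thmx}

For finite-dimensional $G^0$ and $\dad(G)\geq1$, this is strictly better than \eqref{eq:old} unless $\dad(G)=1$ and $\dim(G^0)=0$, where the two agree. No bound in terms of $\dim(G^0)$ can be smaller than $\max\{1,\dim(G^0)\}$ (Example~\ref{ex:sharp}). We do not decide whether the $+1$ is needed when $\dim(G^0)\geq1$. In dimension zero we get the exact value:

\begin{corx}\label{Cor:B}
If $G$ is as in Theorem~\ref{Thm:A} and ample, then $C_r^*(G;\Sigma)$ has nuclear dimension zero if it is AF, and one otherwise. This applies to all second-countable principal ample groupoids of local polynomial growth.
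\end{corx}

Since the bound is uniform, it also reaches groupoids of infinite dynamic asymptotic dimension, about which \eqref{eq:old} says nothing. Free actions of $\bigoplus_{\mathbb N}\mathbb Z$, minimal or not, are examples:

\begin{corx}\label{Cor:C}
Let $\Gamma$ be a countable group whose finitely generated subgroups are virtually nilpotent. If $\Gamma$ acts on a compact metrisable space $X$ and all stabilisers are torsion groups, then $\dn(C(X)\rtimes_r\Gamma)\leq\dim(X)+1$.
\end{corx}

The other estimate of B\"onicke and Li \cite[Theorem~A]{BL} concerns subhomogeneous algebras, where the isotropy may have elements of infinite order. It is multiplicative as well; see \cite{aHW,GKM} for later work on this class. A small change to their argument gives the optimal form (see Theorem~\ref{thm:sh}):

\begin{thmx}\label{Thm:D}
Let $\Sigma$ be a twist over a second-countable, locally compact, Hausdorff \'etale groupoid $G$. If $C^*(G;\Sigma)$ is subhomogeneous, then
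$$\dn(C^*(G;\Sigma))\leq\dim(G^0)+\sup_{x\in G^0}\mathrm{asdim}(G_x^x).$$
\end{thmx}

To prove Theorem~\ref{Thm:A} we cut the algebra along a single approximately central ``wall''. Away from the wall, $\dim(G^0)+1$ colours suffice. The wall is chosen so that every local pattern occurring in it occurs many more times outside it. An approximately central unitary then moves the wall into these spare copies, where it costs one further colour.

This outline is the one used for uniform Roe algebras in \cite{GLZZ}, and Section~\ref{sec:absorb} is an abstract counterpart of their twisted partitions of unity. Related absorption arguments appear in \cite{BW19,EFS}. The matching in \cite{GLZZ} comes from Hall's theorem and a compactness argument on one discrete space, so it carries no continuity in a given unit space, and neither isotropy nor positive dimension is present. The main new step here is the construction of the wall (Proposition~\ref{prop:cut}). We select annuli of small weight, as in ball carving (compare \cite{AB}), but we do so separately in each irreducible representation of the relevant finite isotropy groups. Hall's theorem is replaced by Robert's comparison theorem \cite{Rob}, which applies because \eqref{eq:old} already makes the nuclear dimension finite.

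Section~\ref{sec:sh} contains the proof of Theorem~\ref{Thm:D} and three lemmas on the subhomogeneous algebras attached to compact subgroupoids. Theorem~\ref{Thm:A} is proved in Section~\ref{sec:dad}. The corollaries and two open questions are in Section~\ref{sec:app}.

\section{Subhomogeneous algebras and compact subgroupoids}\label{sec:sh}

\textbf{From now on $G$ is a second-countable, locally compact, Hausdorff \'etale groupoid, and $\Sigma$ is a twist over $G$.} We write $X=G^0$ and $A=C_r^*(G;\Sigma)$, and regard elements of $A$ as continuous sections of the line bundle of $\Sigma$. The isotropy $\Iso(G)=\{g\mid r(g)=s(g)\}$ is closed in $G$.

A $\Cs$-algebra has nuclear dimension at most $n$ if its identity map is a point-norm limit of maps $\sum_{i=0}^n\varphi_i\psi_i$, where $\psi_i$ is a completely positive contractive (c.p.c.) map into a finite-dimensional $\Cs$-algebra $F_i$, and $\varphi_i$ is a c.p.c.\ order zero map on $F_i$. All order zero maps below are c.p.c. Such a map has the form $\varphi(x)=\varphi(1)\pi(x)$ for a $*$-homomorphism $\pi$ into the bidual which commutes with $\varphi(1)$ \cite{WZ09}. Order zero maps on finite-dimensional algebras lift along surjections \cite{KW04}. Our reference for dimension theory is \cite{Eng}.

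\subsection{An additive bound}
Let $\sigma_x$ be the $2$-cocycle that $\Sigma$ induces on $G_x^x$.

\begin{thm}\label{thm:sh}
If $C^*(G;\Sigma)$ is subhomogeneous, then
$$\dn(C^*(G;\Sigma))\leq\dim(X)+\sup_{x\in X}\dn(C^*(G_x^x;\sigma_x))\leq\dim(X)+\sup_{x\in X}\mathrm{asdim}(G_x^x).$$
\end{thm}
\begin{proof}
By Winter's theorem \cite{W04}, the nuclear dimension of a separable subhomogeneous algebra is the largest of the dimensions of the spaces $\mathrm{Prim}_k$ of kernels of $k$-dimensional irreducible representations. These spaces are second-countable, locally compact and Hausdorff.

Let $\widetilde X_n$ be the space of orbits with exactly $n$ points. We use the following facts from \cite[Section~2.2]{BL}. The space $\widetilde X_n$ is locally closed in $X/G$, locally compact, Hausdorff, and of dimension at most $\dim(X)$. There is a continuous map $p_k\colon\mathrm{Prim}_k(C^*(G;\Sigma))\to\bigcup_{n\mid k}\widetilde X_n$ whose fibre over $Gx\in\widetilde X_n$ is homeomorphic to $\mathrm{Prim}_{k/n}(C^*(G_x^x;\sigma_x))$. Finally, $C^*(G_x^x;\sigma_x)$ is subhomogeneous and has nuclear dimension at most $\mathrm{asdim}(G_x^x)$.

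Hence $\mathrm{Prim}_k(C^*(G;\Sigma))$ is a countable union of compact sets $P$, each mapped into a single $\widetilde X_n$. The map $p_k|_P$ is closed, so Hurewicz's theorem \cite[Theorem~1.12.4]{Eng} bounds $\dim(P)$ by $\dim(\widetilde X_n)$ plus the supremum of the dimensions of the fibres. The countable sum theorem finishes the proof.
\end{proof}

The trivial bundle $[0,1]^N\times\mathbb Z^h$ has $\Cs$-algebra $C([0,1]^N\times\mathbb T^h)$, so equality occurs for all values of the two parameters.

\subsection{The algebras of compact subgroupoids}\label{sec:compact}
In this subsection $X$ is compact, $\dim(X)\leq N<\infty$, and all subgroupoids contain $X$. For a precompact set $K\subseteq G$, let $A(K)\subseteq A$ be the space of continuous sections vanishing outside $K$. Since $K$ is covered by finitely many bisections, the norm of $A(K)$ is equivalent to the supremum norm. The interior $O$ of a compact subgroupoid is an open subgroupoid, so $A(O)$ is a $\Cs$-subalgebra containing $C(X)$.

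If $C(Y)$ is a central unital subalgebra of a $\Cs$-algebra $B$, the \emph{fibre} at $y\in Y$ is $B_y=B/C_0(Y\setminus\{y\})B$. For $b\in B$, the function $y\mapsto\norm{b(y)}$ is upper semicontinuous with supremum $\norm b$, and $\norm{b(y)}=\inf\{\norm{fb}\mid f\in C(Y),\ f(y)=1\}$. We fix a free ultrafilter $\omega$ on $\mathbb N$ and write $B_\omega$ for the norm ultrapower.

\begin{lemma}\label{lem:fibres}
Let $C$ be a compact subgroupoid with interior $O$, and put $Y=X/C$ and $B=A(O)$.
\begin{enumerate}
\item The space $Y$ is compact and metrisable, $\dim(Y)\leq N$, and $C(Y)$ is central in $B$. The fibre $B_y$ is the twisted algebra of the finite groupoid $O|_y$, and its linear dimension is bounded by a constant $M$.
\item The spectrum of $C(Y)_\omega$ has dimension at most $N$, and the fibres of $B_\omega$ over it have linear dimension at most $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
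(1) The orbit relation of $C$ is closed, so $Y$ is compact and metrisable. Functions constant on $C$-orbits commute with $B$. By the equivalence of norms, $C_0(Y\setminus\{y\})B$ consists of the sections vanishing on $O|_y$, which identifies the fibres.

For $V$ in a countable base of $X$, let $X_V$ be the set of $x\in V$ whose $C$-orbit meets $V$ only in $x$. The set $V\setminus X_V$ is the image under $s$ of a relatively open subset of $C$. As $C$ is a finite union of compact sets on which $s$ is injective, this image is a finite union of locally closed sets. The same then holds for $X_V$, so $X_V$ is $\sigma$-compact. The sets $X_V$ cover $X$, and the quotient map is injective on each of them. Thus $Y$ is a countable union of compact sets that embed into $X$, and $\dim(Y)\leq N$.

(2) The spectrum is a closed subset of $\beta(Y\times\mathbb N)$, and $\dim\beta(Y\times\mathbb N)=\dim(Y)$. Let $b_0,\dots,b_M\in B_\omega$ be represented by contractions $b_{i,k}\in B$. Let $\varepsilon>0$, and take a finite $\varepsilon$-net in the unit sphere of $(\mathbb C^{M+1},\norm\cdot_1)$. For each $k$, the open sets
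$$\Big\{y\in Y\ \Big|\ \Big\|\sum_i\lambda_ib_{i,k}(y)\Big\|<2\varepsilon\Big\},$$
with $\lambda$ in the net, cover $Y$. Choose continuous $f_{\lambda,k}\colon Y\to[0,1]$ supported in these sets with $\max_\lambda f_{\lambda,k}=1$. A given character of $C(Y)_\omega$ takes the value $1$ on some $(f_{\lambda,k})_k$, and then $\sum_i\lambda_ib_i$ has norm at most $2\varepsilon$ in its fibre. Since $\varepsilon$ was arbitrary, $b_0,\dots,b_M$ are linearly dependent in that fibre.
\end{proof}

The next lemma splits $B$, approximately centrally, into parts on which finitely many given elements are ordered by rank. When there is isotropy, the order depends on the irreducible representation and not only on the orbit, so functions on $X$ would not be enough.

\begin{lemma}\label{lem:select}
Let $O$ and $B$ be as in Lemma~\ref{lem:fibres}, and let $H$ be an open subgroupoid with $O\cap\Iso(G)\subseteq H\subseteq O$. Let $S\subseteq B_\omega$ be separable, and let $(x_\lambda)_{\lambda\in\Lambda}$ be a finite family of positive contractions in $S$. Then there are commuting positive contractions $z_{c,\rho}\in A(H)_\omega\cap S'$, where $0\leq c\leq N$ and $\rho$ runs through the total orders on $\Lambda$, such that:
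\begin{enumerate}
\item $z_{c,\rho}z_{c,\rho'}=0$ for $\rho\neq\rho'$, and $\prod_c\big(1-\sum_\rho z_{c,\rho}\big)=0$;
\item for $z=z_{c,\rho}$ and $\lambda\leq_\rho\lambda'$, there is a contraction $w\in B_\omega$ commuting with $z$ such that $z(x_\lambda-\frac12)_+=zw^*x_{\lambda'}w$.
\end{enumerate}
\end{lemma}
\begin{proof}
By passing to representing sequences, it suffices to take $S\subseteq B$ finite and to achieve all relations up to a given $\varepsilon>0$, with $z_{c,\rho}\in A(H)$ and $w\in B$.

Let $y\in Y$. To each matrix summand of $B_y$ assign an order $\rho$ along which the ranks of the elements $(x_\lambda(y)-\frac12)_+$ in that summand are non-decreasing. Let $e_{y,\rho}$ be the sum of the units of the summands assigned to $\rho$. For $\lambda\leq_\rho\lambda'$ there is a contraction $w_y\in B_y$ with
$$e_{y,\rho}(x_\lambda(y)-\tfrac12)_+=e_{y,\rho}w_y^*x_{\lambda'}(y)w_y,$$
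because $(x_\lambda-\frac12)_+\leq\frac12$, while $x_{\lambda'}\geq\frac12$ on the range of $(x_{\lambda'}-\frac12)_+$. Central elements of $B_y$ are supported on the isotropy, so they lie in the image of $A(H)$. Keeping the notation, lift the $e_{y,\rho}$ to pairwise orthogonal positive contractions in $A(H)$, and the $w_y$ to contractions in $B$.

Put $Y_0=Y$ and $S_0=S$. Suppose that we have a closed set $Y_c\subseteq Y$ with $\dim(Y_c)\leq N-c$ and a finite set $S_c\subseteq B$. Each $y\in Y_c$ has a neighbourhood $V_y$ over which all of
$$1-\sum_\rho e_{y,\rho},\quad[e_{y,\rho},b]\ \ (b\in S_c),\quad[e_{y,\rho},w_y],\quad e_{y,\rho}\big((x_\lambda-\tfrac12)_+-w_y^*x_{\lambda'}w_y\big)$$
have norm less than $\varepsilon$. Cover $Y_c$ by finitely many open subsets of $Y$, each inside some $V_y$, whose boundaries meet $Y_c$ in sets of dimension at most $N-c-1$. Removing from each the closures of its predecessors, we get a finite family $\mathcal W_c$ of disjoint open sets $W\subseteq V_{y(W)}$ such that $Y_{c+1}=Y_c\setminus\bigcup\mathcal W_c$ has dimension at most $N-c-1$. Let $S_{c+1}$ consist of $S_c$ and the elements $e_{y(W),\rho}$ with $W\in\mathcal W_c$.

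Since $Y_{N+1}$ is empty, $\mathcal W_0,\dots,\mathcal W_N$ together cover $Y$. Choose $[0,1]$-valued $f_W,f'_W\in C_c(W)$ such that $f_Wf'_W=f_W$ and the sets $\{f_W=1\}$ cover $Y$. Put
$$z_{c,\rho}=\sum_{W\in\mathcal W_c}f_We_{y(W),\rho},\qquad w=\sum_{W\in\mathcal W_c}f'_Ww_{y(W)}.$$
All the relations hold up to $\varepsilon$ in every fibre, and hence in $B$. In particular, elements with different $c$ almost commute by the choice of the sets $S_c$.
\end{proof}

Finally, pieces of several such algebras can be glued along commuting elements without raising the dimension.

\begin{lemma}\label{lem:glue}
Let $\mathcal G\subseteq A_\omega$, and let $p_1,\dots,p_k\in A_\omega$ be positive elements which commute with each other and with $\mathcal G$, and whose sum is invertible. Suppose that for each $l$ there is a compact subgroupoid $C_l$, with interior $O_l$, such that $A(O_l)_\omega$ contains $p_1,\dots,p_k$ and $p_l\mathcal G$. Then $\mathcal G$ lies in a $\Cs$-subalgebra $E\subseteq A_\omega$ with $\dn(E)\leq N$.
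\end{lemma}
\begin{proof}
Put $B_l=A(O_l)_\omega$ and $Z_l=C(X/C_l)_\omega$. Then $Z_l$ is central in $B_l$, and $Z_l\subseteq C(X)_\omega\subseteq B_{l'}$ for all $l'$. So $1$ and the sets $p_lZ_l$ generate a commutative $\Cs$-algebra $C(\Xi)\subseteq\bigcap_lB_l$. It commutes with $\mathcal G$, since $fp_lx=p_lxf=xp_lf$ for $f\in Z_l$ and $x\in\mathcal G$. Let $E$ be generated by $C(\Xi)$ and $\mathcal G$. For $e\in E$ we have $p_le\in B_l$ if and only if $p_l^{1/2}e\in B_l$. Hence the elements with this property form a $\Cs$-algebra, and $p_lE\subseteq B_l$.

Choose $\varepsilon>0$ such that the closed sets $\Xi_l=\{p_l\geq\varepsilon\}$ cover $\Xi$. The unital $*$-homomorphism $Z_l\to C(\Xi_l)$, $f\mapsto(p_lf)/p_l$, induces a continuous map from $\Xi_l$ to the spectrum of $Z_l$. Let $F\subseteq\Xi_l$ be the preimage of a character $\chi$, and let $E_F=E/C_0(\Xi\setminus F)E$. Take $M$ from Lemma~\ref{lem:fibres} for $C_l$. Any $M+1$ elements of $E$ have a non-trivial linear combination $e$ such that $p_le$ vanishes in the fibre $(B_l)_\chi$. This means that
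$$\inf\{\norm{fp_le}\mid f\in Z_l,\ \chi(f)=1\}=0.$$
For such $f$ we have $fp_l=p_l\geq\varepsilon$ on $F$, so $e$ vanishes in $E_F$. Thus $E_F$ is finite-dimensional. It contains $C(F)$, so $F$ is finite. It also follows that all fibres of $E$ over $\Xi$ are finite-dimensional.

Given a finite open cover of $\Xi_l$, each $\chi$ therefore has an open neighbourhood whose preimage is a finite disjoint union of open sets refining the cover. By Lemma~\ref{lem:fibres}(2), these neighbourhoods have a finite open refinement of multiplicity at most $N+1$. Pulling it back shows that $\dim(\Xi_l)\leq N$. By the sum theorem, $\dim(\Xi)\leq N$.

For $\xi\in\Xi$, let $\psi_\xi\colon E\to E_\xi$ be the quotient map, and let $\varphi_\xi\colon E_\xi\to E$ be an order zero lift of the identity. On a given finite set, $\varphi_\xi\psi_\xi$ is as close as we like to the identity in all fibres over a neighbourhood of $\xi$. Refine these neighbourhoods by a finite open cover made of $N+1$ families of pairwise disjoint sets $V$ \cite[Proposition~1.5]{KW04}, and take a subordinate partition of unity $(f_V)$. Then $\sum_Vf_V\varphi_{\xi(V)}\psi_{\xi(V)}$ is an approximation with $N+1$ colours.
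\end{proof}

\section{Nuclear dimension for groupoids of finite dynamic asymptotic dimension}\label{sec:dad}

\begin{defi}[{\cite[Definition~5.1]{GWY17}}]
We write $\dad(G)\leq d$ if, for each open precompact $K\subseteq G$, the set $s(K)\cup r(K)$ can be covered by open sets $U_0,\dots,U_d\subseteq X$ such that each $K\cap G|_{U_j}$ generates a precompact subgroupoid.
\end{defi}

Until the last paragraph of this section, we assume that $X$ is compact and that $d=\dad(G)$ and $N=\dim(X)$ are finite. By \eqref{eq:old}, $n=\dn(A)$ is finite. We keep the conventions of Section~\ref{sec:compact}, write $\langle K\rangle$ for the subgroupoid generated by $K\cup X$, and put $\Aww=(A_\omega)_\omega$. For $\Cs$-subalgebras $E_m\subseteq A_\omega$, the image of $\prod_mE_m$ in $\Aww$ is denoted by $\prod_\omega E_m$.

\subsection{Enlarging subgroupoids and comparing positive elements}
If $K\supseteq X$ is compact and symmetric, the sets $K^l\cap G_x$ increase strictly with $l$ until they become constant. So if the source fibres of $\langle K\rangle$ have at most $M$ elements, then $\langle K\rangle=K^M$ is compact. In particular, a precompact subgroupoid with a compact generating set is compact.

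\begin{lemma}\label{lem:enlarge}
If $C$ is a compact subgroupoid and $J\subseteq\Iso(G)$ is compact, then $C\cup J$ lies in the interior of a compact subgroupoid.
\end{lemma}
\begin{proof}
The set $J'$ of all products $cgc^{-1}$ with $c\in C$ and $g\in J\cup J^{-1}\cup X$ is a compact subset of $\Iso(G)$. Apply the definition of $\dad(G)\leq d$ to a neighbourhood of $J'$. Every isotropy group of $\langle J'\rangle$ lies in one of the resulting $d+1$ precompact subgroupoids, so $\langle J'\rangle$ is compact. It is normalised by $C$. Hence $C'=\langle J'\rangle C$ is a compact subgroupoid containing $C\cup J$.

Let $M$ bound the size of the source fibres of $C'$, and let $V_k$ be compact symmetric neighbourhoods decreasing to $C'$. Suppose that each $\langle V_k\rangle$ has a source fibre with more than $M$ elements. Then $V_k^M$ contains $M+1$ distinct elements with a common source. Along a subsequence they converge to elements of $C'$ with a common source. The limits are distinct because $s$ is locally injective, which is a contradiction. So some $\langle V_k\rangle$ is compact.
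\end{proof}

We write $a\precsim b$ for Cuntz subequivalence, $[a]$ for the Cuntz class, and $\mathrm{her}(b)$ for the hereditary subalgebra generated by $b$. We use two standard facts about positive elements \cite[Section~2]{Ror}. If $\norm{a-b}<\varepsilon$, then $(a-\varepsilon)_+\precsim b$. If $a\precsim b$ and $\varepsilon>0$, then there are $\varepsilon'>0$ and $x$ with
\begin{equation}\label{eq:rordam}
x^*x=(a-\varepsilon)_+,\qquad xx^*\in\mathrm{her}((b-\varepsilon')_+).
\end{equation}

\begin{lemma}\label{lem:comp}
Let $a,b_0,\dots,b_n\in\Aww$ be positive and let $k\geq1$. If $(k+1)[a]\leq k[b_l]$ for all $l$, then $[a]\leq\sum_l[b_l]$.
\end{lemma}
\begin{proof}
For $A$ in place of $\Aww$ this is Robert's theorem that nuclear dimension at most $n$ implies $n$-comparison \cite{Rob}. We check that the property passes from an algebra $D$ to $D_\omega$. Represent the elements by positive sequences $(a_m)$ and $(b_{l,m})$, and let $\varepsilon>0$. By the two facts above, there is $\varepsilon'>0$ such that
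$$(k+1)[(a_m-\varepsilon)_+]\leq k[(b_{l,m}-\varepsilon')_+]$$
for all $l$ and $\omega$-almost all $m$. For these $m$ we get $(a_m-\varepsilon)_+\precsim\bigoplus_l(b_{l,m}-\varepsilon')_+$. By \eqref{eq:rordam}, $(a_m-2\varepsilon)_+=x_m^*f(\bigoplus_lb_{l,m})x_m$, where $f(t)=\min\{1,t/\varepsilon'\}$ and $\norm{x_m}^2\leq\norm{a_m}$. Hence $(a-2\varepsilon)_+\precsim\bigoplus_lb_l$.
\end{proof}

\subsection{Construction of the wall}
In the following proposition $q$ is the wall. Condition (2) says that the part of the wall seen by $b_\alpha$ has a copy under $t_\alpha$. Condition (3) says that the complement of the wall is $N$-dimensional.

\begin{prop}\label{prop:cut}
Let $b_1,\dots,b_P\in A$ be positive contractions, repetitions allowed, and let $0<\delta<1$. There are commuting positive contractions $q,q',t_1,\dots,t_P\in\Aww\cap A'$, elements $w_1,\dots,w_P\in\Aww$, and $\Cs$-subalgebras $E_m\subseteq A_\omega$ with $\dn(E_m)\leq N$, such that:
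\begin{enumerate}
\item $qq'=q$, and $q',t_1,\dots,t_P$ are pairwise orthogonal;
\item $w_\alpha^*w_\alpha=q'(b_\alpha-\delta)_+$, $\ t_\alpha w_\alpha=w_\alpha$, and $w_\alpha w_\alpha^*\in\overline{b_\alpha\Aww b_\alpha}$;
\item $\prod_\omega E_m$ contains $(1-q)A$ and $t_1A,\dots,t_PA$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $(b_i)_{i\in I}$ be the list in which each of $b_1,\dots,b_P$ is repeated $(n+1)(2^{d+1}+1)$ times, and put $\nu=\abs I$.

\smallskip
\emph{Step 1: slowly varying functions and subgroupoids.}
Fix an increasing sequence of compact symmetric sets $K_m\supseteq X$ whose interiors cover $G$. By \cite[Proposition~7.1]{GWY17}, for each $m$ there are open sets $U_0,\dots,U_d\subseteq X$ with $\langle K_m\cap G|_{U_j}\rangle$ precompact, and non-negative $h_j\in C_c(U_j)$ with $\sum_jh_j^2=1$, which vary by less than $(2m\sqrt{d+1})^{-1}$ along the arrows of $K_m$. Put $u_{j,m}=\min\{1,(2\sqrt{d+1}\,h_j-1)_+\}$. Then
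\begin{equation}\label{eq:slow}
\max_ju_{j,m}=1,\qquad\abs{u_{j,m}(r(g))-u_{j,m}(s(g))}\leq1/m\quad(g\in K_m).
\end{equation}
In particular $u_j=(u_{j,m})_m\in\Aww$ commutes with $A$.

Let $K_{j,m}$ be the set of arrows in $K_m$ with source or range in $\supp u_{j,m}$. It is a compact subset of $G|_{U_j}$, so $\langle K_{j,m}\rangle$ is compact. By Lemma~\ref{lem:enlarge}, we can choose compact subgroupoids $C_{0,m},\dots,C_{d,m}$ one after the other, and then $C'_{0,m},\dots,C'_{d,m}$, whose interiors satisfy
$$O_{j,m}\supseteq K_{j,m}\cup\bigcup_{j'<j}\big(C_{j',m}\cap\Iso(G)\big),\qquad O'_{j,m}\supseteq C_{j,m}\cup\bigcup_{j'\leq d}\big(C_{j',m}\cap\Iso(G)\big).$$
The open subgroupoid
$$H_{j,m}=O_{j,m}\cap\dots\cap O_{d,m}\cap O'_{0,m}\cap\dots\cap O'_{d,m}$$
contains $O_{j,m}\cap\Iso(G)$. We also have
\begin{equation}\label{eq:local}
f(u_{j,m})a,\ af(u_{j,m})\in A(O_{j,m})\qquad(a\in A(K_m),\ f\in C_0(0,1]).
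\end{equation}

\smallskip
\emph{Step 2: annuli.}
Let $\mathcal L$ be a disjoint union of sets $\mathcal L_0,\dots,\mathcal L_N$, each with $2\nu^2+\nu+1$ elements. Choose $\kappa>0$ and numbers $\theta_\ell$, $\ell\in\mathcal L$, such that the intervals $[\theta_\ell-3\kappa,\theta_\ell+3\kappa]$ are disjoint and lie in $(0,1)$. For $\tau\in\{0,1\}$, let $\beta^\tau_\ell\colon[0,1]\to[0,1]$ be a continuous function which equals $1$ exactly when $\abs{t-\theta_\ell}\leq(\tau+1)\kappa$, and equals $0$ exactly when $\abs{t-\theta_\ell}\geq(\tau+2)\kappa$.

Put $\Lambda=I\times\{0,1\}\times\mathcal L$. For each $0\leq c\leq N$ and each total order $\rho$ on $\Lambda$, we choose $\nu+1$ distinct indices $\ell_*$ and $\ell_i$ $(i\in I)$ in $\mathcal L_c$, which we call \emph{used} by $(c,\rho)$. For each $i$ we also choose an injection $\ell\mapsto\ell^{(i)}$ from the used indices to the unused indices in $\mathcal L_c$. We require
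\begin{equation}\label{eq:order}
(i,0,\ell_*)\leq_\rho(i,0,\ell_i),\qquad(i,1,\ell)\leq_\rho(i,1,\ell^{(i)})\quad(\ell\text{ used}).
\end{equation}
To achieve this, first set aside, for each $i$, the $\nu+1$ indices $\ell\in\mathcal L_c$ for which $(i,1,\ell)$ is largest. They will be the indices $\ell^{(i)}$. At least $\nu^2+1$ indices remain. Among these mark, for each $i$, the $\nu$ indices for which $(i,0,\ell)$ is largest. Take for $\ell_*$ a remaining unmarked index, and pick distinct $\ell_i$ one at a time among those marked for $i$. The dependence of these indices on $(c,\rho)$ is suppressed in the notation.

\smallskip
\emph{Step 3: the recursion.}
For $j=0,\dots,d$ in turn, we construct positive contractions $z_{j,c,\rho}=(z_{j,c,\rho,m})_m\in\Aww$. For fixed $m$, the elements $z_{j,c,\rho,m}$ will all commute with each other. Moreover, $z_{j,c,\rho,m}$ will lie in $A(H_{j,m})_\omega$ and commute with $A(O_{j,m})$. By \eqref{eq:local}, we then have $[u_{j,m}z_{j,c,\rho,m},a]=[u_{j,m},a]z_{j,c,\rho,m}$ for $a\in A(K_m)$. So $u_jz_{j,c,\rho}$ commutes with $A$.

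Let $C(\Omega)\subseteq\Aww\cap A'$ be generated by $1,u_0,\dots,u_d$ and the elements $u_jz_{j,c,\rho}$ constructed so far. The space $\Omega$ is compact and metrisable, and we regard $z_{j,c,\rho}$ as a continuous function on $\{u_j>0\}$. Whenever the algebra grows, we pull back all sets and functions to the new spectrum.

For $i\in I$, the algebra $C(\Omega)$ and the element $b_i$ define a unital $*$-homomorphism $C(\Omega\times[0,1])\to\Aww$. For open $U\subseteq\Omega\times[0,1]$, let $\mu_i(U)$ be the Cuntz class of the image of a non-negative function which is non-zero exactly on $U$. The map $\mu_i$ is monotone, subadditive, and additive on disjoint sets. By \eqref{eq:rordam} it has the following regularity property.
\begin{itemize}
\item[(R)] If $\mu_i(U)\leq k\mu_i(V)$ and $U'$ is open with $\overline{U'}\subseteq U$, then $\mu_i(U')\leq k\mu_i(V')$ for some open $V'$ with $\overline{V'}\subseteq V$.
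\end{itemize}
For $T\subseteq\Omega$ write $T^+=T\times(0,1]$. Before stage $j$, the wall is the closed set
$$\Gamma_j=\bigcup_{j'<j}\ \bigcup_{c,\rho}\big\{z_{j',c,\rho}\geq\tfrac12,\ \abs{u_{j'}-\theta_{\ell_*}}\leq\kappa\big\}.$$
We maintain pairwise disjoint open sets $T_i\subseteq\Omega\setminus\Gamma_j$ and open sets $U_i\supseteq\Gamma_j\times[\delta,1]$ such that
\begin{equation}\label{eq:inv}
\mu_i(U_i)\leq2^j\mu_i(T_i^+)\qquad(i\in I).
\end{equation}
For $j=0$ all these sets are empty.

We carry out stage $j$. By (R), there are open sets $U'_i\supseteq\Gamma_j\times[\delta,1]$ and $V_i$ with $\overline{V_i}\subseteq T_i^+$ and
\begin{equation}\label{eq:shrunk}
\mu_i(U'_i)\leq2^j\mu_i(V_i).
\end{equation}
Choose continuous functions $y_i^0,y_i^1\colon\Omega\times[0,1]\to[0,1]$ such that
\begin{itemize}
\item $y_i^0$ equals $1$ on $(\Omega\times[\delta,1])\setminus U'_i$ and vanishes outside $(\Omega\setminus\Gamma_j)^+$;
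\item $y_i^1$ equals $1$ on $\overline{V_i}$ and vanishes outside $T_i^+$.
\end{itemize}
Put $x_{i,\tau,\ell}=y_i^\tau\beta_\ell^\tau(u_j)$, viewed both as a function and, through $b_i$, as an element of $\Aww$. It lies in $\prod_\omega A(O_{j,m})_\omega$. Indeed, this algebra contains the current $C(\Omega)$, because $H_{j',m}\subseteq O_{j,m}$ for $j'<j$, and it contains $A\beta_\ell^\tau(u_j)$ by \eqref{eq:local}.

Represent the $x_{i,\tau,\ell}$ by positive contractions in $A(O_{j,m})_\omega$. For each $m$, apply Lemma~\ref{lem:select} to these representatives, with $H=H_{j,m}$ and with a set $S$ that also contains $A(O_{j,m})$ and all earlier $z_{j',c,\rho,m}$. This defines the elements $z_{j,c,\rho,m}$, and they have the announced properties. Abbreviate $z_{c,\rho}=z_{j,c,\rho}$. By part (2) of that lemma, whenever $(i,\tau,\ell)\leq_\rho(i,\tau,\ell')$ and $t\geq0$,
\begin{equation}\label{eq:compare}
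\mu_i\big(\{z_{c,\rho}>t,\ x_{i,\tau,\ell}>\tfrac12\}\big)\leq\mu_i\big(\{z_{c,\rho}>t,\ x_{i,\tau,\ell'}>0\}\big).
\end{equation}
By part (1) and the choice of the $\theta_\ell$, the sets
\begin{equation}\label{eq:cells}
\big\{z_{c,\rho}>0,\ \abs{u_j-\theta_\ell}<3\kappa\big\}\qquad(\ell\in\mathcal L_c)
\end{equation}
are pairwise disjoint as $c$, $\rho$ and $\ell$ vary.

Define a closed set $\Delta$ and open sets $Q_i$ and $\widetilde T_i$ by
\begin{align*}
\Delta&=\bigcup_{c,\rho}\ \bigcup_{\ell\text{ used}}\big\{z_{c,\rho}\geq\tfrac14,\ \abs{u_j-\theta_\ell}\leq2\kappa\big\},\\
Q_i&=\bigcup_{c,\rho}\big\{z_{c,\rho}>\tfrac14,\ \abs{u_j-\theta_{\ell_i}}<2\kappa\big\}\setminus\Gamma_j,\qquad\widetilde T_i=(T_i\setminus\Delta)\sqcup Q_i.
\end{align*}
The set $\Delta$ contains every $Q_i$ and $\Gamma_{j+1}\setminus\Gamma_j$. Together with \eqref{eq:cells}, this shows that the $\widetilde T_i$ are pairwise disjoint and miss $\Gamma_{j+1}$. By the choice of $y_i^0$, the open set
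$$\widetilde U_i=U'_i\cup\bigcup_{c,\rho}\big\{z_{c,\rho}>\tfrac14,\ x_{i,0,\ell_*}>\tfrac12\big\}$$
contains $\Gamma_{j+1}\times[\delta,1]$. The sets $\{z_{c,\rho}>\frac14,\ x_{i,0,\ell_i}>0\}$ are pairwise disjoint subsets of $Q_i^+$. So \eqref{eq:order} and \eqref{eq:compare} give
\begin{equation}\label{eq:new}
\mu_i(\widetilde U_i)\leq\mu_i(U'_i)+\mu_i(Q_i^+).
\end{equation}

It remains to control the part of $T_i$ that was removed. By the choice of $y_i^1$,
$$V_i\subseteq(T_i\setminus\Delta)^+\cup\bigcup_{c,\rho}\ \bigcup_{\ell\text{ used}}\big\{z_{c,\rho}>0,\ x_{i,1,\ell}>\tfrac12\big\}.$$
By \eqref{eq:cells}, the corresponding sets $\{z_{c,\rho}>0,\ x_{i,1,\ell^{(i)}}>0\}$ are pairwise disjoint. They lie in $(T_i\setminus\Delta)^+$, since $\ell^{(i)}$ is not used by $(c,\rho)$. So \eqref{eq:order} and \eqref{eq:compare} give $\mu_i(V_i)\leq2\mu_i((T_i\setminus\Delta)^+)$. With \eqref{eq:shrunk} and \eqref{eq:new}, we obtain
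$$\mu_i(\widetilde U_i)\leq2^{j+1}\mu_i((T_i\setminus\Delta)^+)+\mu_i(Q_i^+)\leq2^{j+1}\mu_i(\widetilde T_i^+).$$
This is \eqref{eq:inv} for $j+1$. From now on $\Omega$, $T_i$ and $U_i$ denote the objects obtained after stage $d$, and $\Gamma=\Gamma_{d+1}$.

\smallskip
\emph{Step 4: the complement of the wall.}
Let $D_m\subseteq A_\omega$ be the commutative $\Cs$-algebra generated by $C(X)$ and all $z_{j,c,\rho,m}$. It lies in $A(O'_{j,m})_\omega$ for every $j$. Put
$$\gamma_m=\prod_{j,c,\rho}\big(1-\min\{1,2z_{j,c,\rho,m}\}\,\beta^0_{\ell_*}(u_{j,m})\big)\in D_m.$$
Then $\gamma=(\gamma_m)_m$ belongs to $C(\Omega)$, and its zero set is $\Gamma$.

Fix $m\geq4/\kappa$. We verify the hypotheses of Lemma~\ref{lem:glue} for
$$\mathcal G_m=\{\gamma_mya\gamma_m\mid y\in D_m,\ a\in A(K_m)\}.$$
Given $(j,c,\rho)$, write $z=z_{j,c,\rho,m}$, $u=u_{j,m}$ and $\theta=\theta_{\ell_*}$. Let $\chi\colon[0,1]\to[0,1]$ be continuous, equal to $0$ on $[0,\theta-\kappa/2]$ and to $1$ on $[\theta+\kappa/2,1]$. Put
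$$p=p_{j,c,\rho}=(z-\tfrac12)_+\chi(u)\in D_m.$$
At each point of the spectrum of $D_m$, some $u_{j,m}$ equals $1$, and for this $j$ some $z_{j,c,\rho,m}$ equals $1$. So the sum of the elements $p_{j,c,\rho}$ is invertible.

Let $a\in A(K_m)$. By \eqref{eq:local}, $\chi(u)a$ lies in $A(O_{j,m})$. This gives $p\,\mathcal G_m\subseteq A(O'_{j,m})_\omega$. It also gives $[p,a]=[\chi(u),a](z-\frac12)_+$, because $z$ commutes with $A(O_{j,m})$. By \eqref{eq:slow}, the section $[\chi(u),a]$ vanishes at $g$ unless $\abs{u(s(g))-\theta}\leq3\kappa/4$. Hence $[\chi(u),a]=[\chi(u),a]f(u)$ for a continuous function $f$ supported in $[\theta-\kappa,\theta+\kappa]$. But $f(u)(z-\frac12)_+\gamma_m=0$. So $[p,a]\gamma_m=0$, and $p$ commutes with $\mathcal G_m$.

Lemma~\ref{lem:glue} yields $E_m\supseteq\mathcal G_m$ with $\dn(E_m)\leq N$. For $m<4/\kappa$ put $E_m=\mathbb C1$. Then $\prod_\omega E_m$ contains $\gamma ya\gamma=\gamma^2ya$ for every $y\in C(\Omega)$ and every compactly supported $a$. Taking closures, we get
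\begin{equation}\label{eq:inE}
C_0(\Omega\setminus\Gamma)\,A\subseteq\textstyle\prod_\omega E_m.
\end{equation}

\smallskip
\emph{Step 5: comparison.}
Fix $\alpha$, and put $k=2^{d+1}$. The $(n+1)(k+1)$ indices $i$ belonging to $\alpha$ share one map $\mu=\mu_i$. Let $U_\alpha$ be the intersection of their sets $U_i$, and $T_\alpha$ the union of their sets $T_i$. Split these indices into $n+1$ groups of size $k+1$. If $T$ is the union of the $T_i$ in one group, then summing \eqref{eq:inv} gives $(k+1)\mu(U_\alpha)\leq k\mu(T^+)$. By Lemma~\ref{lem:comp}, $\mu(U_\alpha)\leq\mu(T_\alpha^+)$. By (R), there are open sets $U'_\alpha\supseteq\Gamma\times[\delta,1]$ and $T'_\alpha$ with $\overline{T'_\alpha}\subseteq T_\alpha$ and $\mu(U'_\alpha)\leq\mu((T'_\alpha)^+)$.

Choose $[0,1]$-valued $t_\alpha\in C_c(T_\alpha)$ equal to $1$ on $T'_\alpha$. Choose $[0,1]$-valued $q,q'\in C(\Omega)$ with $q=1$ on $\Gamma$ and $qq'=q$, and with $\supp q'$ so close to $\Gamma$ that, for every $\alpha$, it misses $\supp t_\alpha$ and $\supp q'\times[\delta,1]\subseteq U'_\alpha$. Then (1) holds, and (3) follows from \eqref{eq:inE}.

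The function $q'(b_\alpha-\delta)_+$ has compact support in $U'_\alpha$. So \eqref{eq:rordam} gives $x\in\Aww$ such that $q'(b_\alpha-\delta)_+\in\mathrm{her}(x^*x)$ and $xx^*\in\mathrm{her}(fb_\alpha)$, where $f\in C(\Omega)_+$ is non-zero exactly on $T'_\alpha$. If $x=v\abs x$ is the polar decomposition, then $w_\alpha=v\,(q'(b_\alpha-\delta)_+)^{1/2}$ lies in $\Aww$ and satisfies (2).
\end{proof}

\subsection{Absorbing the wall in one colour}\label{sec:absorb}
The local patterns to which we apply Proposition~\ref{prop:cut} are the matrix blocks of an approximation with $n+1$ colours.

\begin{lemma}\label{lem:patterns}
Let $\mathcal F\subseteq A$ be finite and $0<\eta<1$. There are $0<\delta<1$ and, for $0\leq i\leq n$, a finite-dimensional algebra $F_i$, a c.p.c.\ map $\psi_i\colon A\to F_i$, an order zero map $\varphi_i\colon F_i\to A$, and positive contractions $g_i\in F_i$ and $e_i\in A$, such that:
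\begin{enumerate}
\item $\psi_i(1)g_i=g_i$, $\ \varphi_i(1)e_i=e_i$, and $e_i$ commutes with $\varphi_i(F_i)$;
\item $\norm{a\varphi_i(\psi_i(1))-\varphi_i(\psi_i(a))}\leq\eta$ and $\norm{[\psi_i(a),g_i]}\leq\eta$ for $a\in\mathcal F$;
\item $S=\sum_i\varphi_i(g_i^2)(e_i-\delta)_+$ satisfies $\norm{S-1}\leq\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite[Proposition~3.2]{WZ10}, there is a net of approximations $\sum_i\varphi_i^0\psi_i^0$ of the identity in which the maps $\psi_i^0$ are asymptotically of order zero. Put $x_i=\psi_i^0(1)$ and $h_i=\varphi_i^0(1)$, and write $\varphi_i^0=h_i\pi_i$. By the structure of order zero maps, $\norm{[\psi_i^0(a),x_i]}\to0$. In an ultrapower along the net, $\varphi_i^0\psi_i^0$ induces a completely positive map dominated by the inclusion of $A$. By Arveson's Radon--Nikodym theorem \cite[Theorem~1.4.2]{Arv}, such a map is multiplication by an element commuting with $A$. Hence $\norm{a\varphi_i^0(x_i)-\varphi_i^0(\psi_i^0(a))}\to0$.

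Fix $\delta>0$ with $6(n+1)\delta<\eta$, and let $f(t)=\max\{t,\delta\}^{-1/2}$. Define
$$\varphi_i=f(h_i)^2\varphi_i^0,\quad\psi_i=f(x_i)\psi_i^0(\cdot)f(x_i),\quad g_i=(x_i-\delta)_+^{1/2},\quad e_i=(h_i-\delta)_+.$$
Then (1) holds. Multiply the last limit relation on the right by $\pi_i(f(x_i)^2)f(h_i)^2$, which has norm at most $\delta^{-2}$. Together with the asymptotic commutation of $\psi_i^0(a)$ and $x_i$, this gives (2) far along the net. Finally, $S=\sum_i\pi_i((x_i-\delta)_+)(h_i-2\delta)_+$ is within $3(n+1)\delta$ of $\sum_i\varphi_i^0(x_i)$, which tends to $1$.
\end{proof}

The next lemma is a rotation argument in the style of Berg \cite{Berg}; compare \cite[Section~3]{GLZZ}.

\begin{lemma}\label{lem:rotate}
Let $q$ and $\sigma$ be orthogonal positive contractions in a unital $\Cs$-algebra. Let $v_1,\dots,v_L$ be contractions with $v_l^*v_lq=q$ and $\sigma v_l=\frac lLv_l$. Then there is a unitary $U$ such that
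$$\norm{U(q+\sigma)U^*-\sigma}\leq1/L,\qquad\norm{[U,a]}\leq4(L+1)^2\max_l\norm{[v_l,a]}$$
for every self-adjoint $a$ commuting with $q$.
\end{lemma}
\begin{proof}
The hypotheses give $qv_l=0$, and $v_l^*v_{l'}=0$ for $l\neq l'$. With $v_0=1$, the formula
$$\Phi\big((f_{ll'})_{l,l'=0}^L\big)=\sum_{l,l'}v_lf_{ll'}(q)v_{l'}^*$$
therefore defines a $*$-homomorphism on $M_{L+1}(C_0(0,1])$. Put $D_t=\mathrm{diag}(t,\frac1L,\frac2L,\dots,1)$. Then $\sigma\Phi(f)=\Phi(D_0f)$, and $q$ is the image of $t\mapsto D_t-D_0$.

Define a continuous path of unitaries $R_t\in M_{L+1}$ with $R_0=1$ as follows. For $t\in[\frac{l-1}L,\frac lL]$ let $R_t=R'_tR_{(l-1)/L}$, where $R'_t$ acts only on the coordinates $l-1$ and $l$, and runs from the identity to their transposition. For such $t$,
$$R_{(l-1)/L}D_tR_{(l-1)/L}^*=\mathrm{diag}\big(\tfrac1L,\dots,\tfrac{l-1}L,t,\tfrac lL,\dots,1\big),$$
with $t$ in position $l-1$. So the $2\times2$ blocks of $R_tD_tR_t^*$ and of $D_0$ in the positions $l-1,l$ both have spectrum in $[\frac{l-1}L,\frac lL]$. The remaining diagonal entries differ by at most $1/L$. Hence $\norm{R_tD_tR_t^*-D_0}\leq1/L$.

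Put $U=1+\Phi(R-1)$. Then $U(q+\sigma)U^*-\sigma$ is the image under $\Phi$ of $t\mapsto R_tD_tR_t^*-D_0$, which gives the first estimate. The second follows from the formula for $\Phi$, as the entries of $R-1$ are bounded by $2$.
\end{proof}

We can now prove Theorem~\ref{Thm:A}, whose statement does not require $X$ to be compact.

\begin{thm}\label{thm:main}
If every compact subset of $G$ lies in an open subgroupoid of finite dynamic asymptotic dimension, then $\dn(C_r^*(G;\Sigma))\leq\dim(G^0)+1$.
\end{thm}
\begin{proof}
We first work under the standing assumptions of this section. Let $\mathcal F\subseteq A$ be a finite set of self-adjoint contractions, let $\varepsilon>0$, and fix an integer $L>1/\varepsilon$. Choose $0<\eta<\min\{\frac12,\varepsilon\}$ such that $4(L+1)^2(3n+7)\eta<\varepsilon$, and such that $\norm{[y,a]}\leq2\eta$ implies $\norm{[y^{1/2},a]}<\varepsilon$ for all contractions $a$ and $y\geq0$ in any $\Cs$-algebra.

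Apply Lemma~\ref{lem:patterns}. Let $\alpha$ run through the matrix summands of $F=\bigoplus_iF_i$, with units $1_\alpha$ and matrix units $\epsilon^\alpha_{kk'}$. In a formula involving $\alpha$, the index $i$ is the one with $1_\alpha\in F_i$. Put $b_\alpha=e_i\varphi_i(\epsilon^\alpha_{11})$. Apply Proposition~\ref{prop:cut} to $\delta$ and the list containing each $b_\alpha$ exactly $L$ times. We obtain $q$, $q'$ and $E_m$, together with $t_{\alpha,l}$ and $w_{\alpha,l}$ for $1\leq l\leq L$.

Let $\psi=\bigoplus_i\psi_i$, and define
$$\varphi\colon F\to\Aww,\quad\varphi(x)=\sum_{\alpha,l}\frac lL\,t_{\alpha,l}\,\varphi_i(1_\alpha x),\qquad\sigma=\varphi(\psi(1)).$$
The $t_{\alpha,l}$ are pairwise orthogonal and commute with $A$, so $\varphi$ has order zero. Also $q\sigma=0$. The first estimate in Lemma~\ref{lem:patterns}(2) holds for each summand $\alpha$ separately, as one sees by multiplying on the right by the support projection of $\varphi_i(1_\alpha)$. By orthogonality,
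\begin{equation}\label{eq:sigma}
\norm{a\sigma-\varphi(\psi(a))}\leq\eta,\qquad\text{and hence}\qquad\norm{[\sigma,a]}\leq2\eta\qquad(a\in\mathcal F).
\end{equation}

Next we construct the contractions for Lemma~\ref{lem:rotate}. Put
$$W_{\alpha,l}=\sum_k\varphi_i(\epsilon^\alpha_{k1})\,w_{\alpha,l}\,\varphi_i(\epsilon^\alpha_{1k}),\qquad W_{i,l}=\sum_{\alpha\colon1_\alpha\in F_i}W_{\alpha,l}.$$
The elements $\varphi_i(1)$ and $\varphi_i(\epsilon^\alpha_{11})$ act as units on $b_\alpha$, and hence on both sides of $w_{\alpha,l}$. Using $\varphi_i(x)\varphi_i(x')=\varphi_i(1)\varphi_i(xx')$, we see that $W_{i,l}$ commutes with $\varphi_i(F_i)$ and that
$$\varphi_i(1)W_{i,l}=W_{i,l},\qquad t_{\alpha,l}W_{\alpha,l}=W_{\alpha,l},\qquad W_{i,l}^*W_{i,l}=q'(e_i-\delta)_+.$$
For $W=W_{i,l}$ and $a\in\mathcal F$, Lemma~\ref{lem:patterns} gives
\begin{align*}
a\varphi_i(g_i)W=a\varphi_i(\psi_i(1))\varphi_i(g_i)W&\approx_\eta\varphi_i(\psi_i(a)g_i)W\\
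&\approx_\eta\varphi_i(g_i\psi_i(a))W=W\varphi_i(g_i)\varphi_i(\psi_i(a))\\
&\approx_\eta W\varphi_i(g_i)\varphi_i(\psi_i(1))a=\varphi_i(g_i)Wa.
\end{align*}
So $V_l=\sum_i\varphi_i(g_i)W_{i,l}$ satisfies $\norm{[V_l,a]}\leq3(n+1)\eta$. The orthogonality of the $t_{\alpha,l}$ and the relation $\psi_i(1)g_i=g_i$ give
$$V_l^*V_l=q'S,\qquad\sigma V_l=\tfrac lLV_l.$$
Put $v_l=V_lS^{-1/2}$. Then $v_l^*v_l=q'$, $\ \sigma v_l=\frac lLv_l$ and $\norm{v_l-V_l}\leq2\eta$. In particular, $\norm{[v_l,a]}\leq(3n+7)\eta$.

Let $U$ be the unitary from Lemma~\ref{lem:rotate}. By \eqref{eq:sigma}, for $a\in\mathcal F$,
$$a(q+\sigma)\approx_\varepsilon aU^*\sigma U\approx_\varepsilon U^*a\sigma U\approx_\varepsilon U^*\varphi(\psi(a))U.$$
The positive contraction $y=1-q-\sigma$ lies in the $\Cs$-algebra generated by $(1-q)A$ and the sets $t_{\alpha,l}A$. That algebra is invariant under multiplication by $A$, and it is contained in $\prod_\omega E_m$. So $\Theta(a)=y^{1/2}ay^{1/2}$ defines a c.p.c.\ map $A\to\prod_\omega E_m$. By \eqref{eq:sigma} and the choice of $\eta$, we have $\norm{\Theta(a)-ay}<\varepsilon$ on $\mathcal F$. Altogether,
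$$\norm{a-\Theta(a)-U^*\varphi(\psi(a))U}<4\varepsilon\qquad(a\in\mathcal F).$$

Since $A$ is separable and nuclear, the Choi--Effros theorem lifts $\Theta$ to c.p.c.\ maps $\Theta_m\colon A\to E_m$. The map $U^*\varphi(\cdot)U$ lifts to order zero maps $F\to A_\omega$. For a suitable $m$, the last estimate holds in $A_\omega$ for these lifts. Compose $\Theta_m$ with an approximation of the identity of $E_m$ that has $N+1$ colours. Lifting all $N+2$ order zero maps from $A_\omega$ to $A$, we obtain an approximation of $\mathcal F$ up to $5\varepsilon$ with $N+2$ colours. Hence $\dn(A)\leq N+1$.

Finally, we remove the standing assumptions. We may still suppose that $\dim(G^0)<\infty$. If $\dad(G)<\infty$ and $G^0$ is not compact, then the Alexandrov groupoid has the same dynamic asymptotic dimension, its unit space is compact of the same dimension, and its twisted $\Cs$-algebra is the unitisation of $A$ \cite[Lemmas~2.6 and~3.8, Proposition~3.13]{CDGHV}. The bound passes to the ideal $A$. In the general case, every finite subset of $A$ is approximately contained in the subalgebra $C_r^*(G';\Sigma|_{G'})$ for an open subgroupoid $G'$ with $\dad(G')<\infty$. All these subalgebras have nuclear dimension at most $\dim(G^0)+1$. By Arveson's extension theorem, so does $A$.
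\end{proof}

\section{Applications to ample groupoids and crossed products}\label{sec:app}

An ample groupoid has \emph{local polynomial growth} if, for each compact open symmetric set $K$, the quantity $\sup_x\abs{K^l\cap G_x}$ is bounded by a polynomial in $l$. The degree may depend on $K$.

\begin{proof}[Proof of Corollary~\ref{Cor:B}]
Here $\dim(G^0)=0$, and a separable $\Cs$-algebra has nuclear dimension zero exactly when it is AF \cite{WZ10}. This gives the first claim. If $G$ has local polynomial growth, then on the open subgroupoid generated by a compact open set the degree can be chosen uniformly. When $G$ is principal, this subgroupoid has finite dynamic asymptotic dimension by a theorem of Austad and B\"onicke \cite[Theorem~A]{AB}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:C}]
We may assume that $\dim(X)<\infty$. Every compact subset of $X\rtimes\Gamma$ lies in the open subgroupoid $X\rtimes\Gamma_0$ for a finitely generated subgroup $\Gamma_0$. Torsion subgroups of a finitely generated virtually nilpotent group are finite, so $\Gamma_0$ acts with finite stabilisers. Such an action has finite dynamic asymptotic dimension by \cite[Corollary~C]{BL}, which rests on work of Bartels and on \cite{GWY17}. Now apply Theorem~\ref{thm:main}.
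\end{proof}

\begin{ex}\label{ex:sharp}
A minimal action of $\mathbb Z$ on the Cantor set has dynamic asymptotic dimension one \cite[Theorem~3.1]{GWY17}. Its crossed product has non-zero $K_1$-group, so it is not AF. Thus Theorem~\ref{Thm:A} is sharp when $\dim(G^0)=0$. The disjoint union of this groupoid with the space $[0,1]^N$ has an $N$-dimensional unit space, and its $\Cs$-algebra has nuclear dimension $\max\{1,N\}$.
\end{ex}

For $N\geq1$, the best possible bound is therefore $N$ or $N+1$. The additional colour in our proof carries the wall, and we have not been able to merge it with one of the colours used on the complement. A similar gap of one remains in the extension theorem of \cite{EFS}.

\begin{quest}
In Theorem~\ref{Thm:A}, can $\dim(G^0)+1$ be replaced by $\max\{1,\dim(G^0)\}$?
\end{quest}

Since the bound no longer mentions the dynamic asymptotic dimension, one may also hope to remove it from the hypothesis. The result of \cite{GLZZ} under property~A, and the comparison theorems of \cite{GL,LMW}, point in this direction.

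\begin{quest}
Does Theorem~\ref{Thm:A} hold for every amenable $G$ whose isotropy groups are locally finite?
\end{quest}

\end{document}
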